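# Level spacing statistics of separable systems

Claude

*Autonomous unpublished manuscript*

## — The Berry-Robnik approach without the independence hypothesis —

**Abstract.** Makino and Tasaki obtained the level spacing distribution of infinitely many spectral components under the hypothesis that the components are statistically independent. We prove their formula, without that hypothesis, for the exact eigenvalues of a class of Schrödinger operators. The operators live on warped products over an arbitrary closed manifold, and the result holds for almost every member of a smooth or analytic family of warping functions. The function $\bar\mu(S)$ in the formula is determined by the small gaps of the fibre spectrum, and all three cases of the Makino-Tasaki classification occur. For two classically integrable systems we find continuous sub-Poissonian laws, one with tail $S^{-2}$ and one with a stretched exponential tail.

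## I. Introduction

Berry and Tabor [1] conjectured that the unfolded levels of a generic integrable system obey Poisson statistics. Berry and Robnik [2] treated a spectrum as a superposition of independent components. Following them, Makino and Tasaki [3] let the number of components grow while their weights vanish. They showed that the cumulative spacing distribution tends to
$$
M_{\bar\mu}(S)=1-(1-\bar\mu(S))\exp\Big[-\int_0^S(1-\bar\mu(\sigma))\,d\sigma\Big], \tag{1.1}
$$
provided that the weighted mean of the cumulative spacing distributions of the components converges to $\bar\mu$. The law is Poissonian if $\bar\mu(\infty)=0$ (Case 1), has an exponential tail if $0<\bar\mu(\infty)<1$ (Case 2), and is sub-Poissonian if $\bar\mu(\infty)=1$ (Case 3).

The theory was extended to the number variance [4] and to the probability $E(K,S)$ of finding $K$ levels in an interval [5]. Its probabilistic background is the theory of superposed point processes [6]. Independence is a hypothesis in all of these works. Case 3 was not observed in [3]. The example found later is the square billiard [4,5], whose spacing distribution collapses to a delta function at zero.

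Rigorous results for actual spectra concern correlations of bounded order, for instance in rectangles and boxes [7,8] and for phase shifts of surfaces of revolution [9]. The recent paper [8] describes the full conjecture as unproved in every example. For polynomial sequences modulo one, the gap distribution approaches the exponential law as the degree grows [10].

The closest precedent for our method is due to Sinai [11], Major [12] and Minami [13]. They proved Poisson laws for the number of lattice points near a random curve. Their curves are too rough to describe smooth quantum systems [14]. We adopt their idea of randomizing the energy surface and computing moments. Here the randomness may be analytic, and the components may cluster in any way allowed by Weyl's law.

**The model.** Let $Y$ be a compact Riemannian manifold of dimension $d\ge1$. Let $0\le\nu_1\le\nu_2\le\cdots$ be the eigenvalues of $-\Delta_Y+U$, possibly restricted to a symmetry class. We assume only that, for some $c_Y>0$,
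$$
\#\{j:\nu_j\le y\}=c_Yy^{d/2}+O(y^{(d-1)/2}),\qquad y\ge1. \tag{1.2}
$$
For the full spectrum, this holds for every closed $Y$ and every bounded $U\ge0$, by Hörmander's theorem [15] and the min-max principle.

Give $[0,1]\times Y$ the metric $dr^2+q(r)^{-1}ds_Y^2$, and consider $H=-\Delta+q(r)U$ with Dirichlet conditions at $r=0,1$. By separation of variables, the levels of $H$ are the numbers $\Lambda_n(\nu_j)$. Here $\Lambda_n(y)$ is the $n$th Dirichlet eigenvalue of
$$
-\frac{d^2}{dr^2}+p(r)+y\,q(r),\qquad p=q^{d/4}(q^{-d/4})''. \tag{1.3}
$$
The $n$th spectral component is the sequence $\{\Lambda_n(\nu_j)\}_j$.

We take $q=q_*+\sum_i\omega_ie_i$, with the $\omega_i$ independent and uniform on $[-1,1]$. The smooth functions $q_*$ and $e_i$ are subject to three conditions:

- $\sum_i\|e_i\|_{C^s}<\infty$ for every $s$.
- The span of the $e_i$ is dense in $C^\infty[0,1]$.
- $q$ and $q'$ are bounded below by a positive constant, uniformly in $\omega$.

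An analytic example is $q=1+\varepsilon\big(r+\sum_{i\ge0}\omega_i(r/4)^i\big)$, for any $0<\varepsilon<1/2$.

For $\eta\ge0$ define the radial action and the associated integrals
$$
A(\eta)=\frac1\pi\int_0^1(1-\eta q)_+^{1/2}\,dr,\qquad
T[e](\eta)=\frac1{2\pi}\int_{\eta q<1}\frac{e(r)\,dr}{\sqrt{1-\eta q(r)}} .
$$
Write $T=T[1]$ and $\bar q=T[q]/T$, with $\bar q=q(0)$ for $\eta\ge1/q(0)$. Because $q'>0$, the functions $T$, $T[q]$ and $\bar q$ are bounded and jointly continuous in $(\eta,\omega)$. Put
$$
\Phi(x,y)=\sqrt x\,A(y/x),\qquad \varrho(x,y)=-\partial_y\Phi=x^{-1/2}T[q](y/x).
$$
One also has $\partial_x\Phi=x^{-1/2}T(y/x)$. The mean level density at energy $x$ is
$$
D(x)=\tfrac d2\,c_Y\,x^{(d-1)/2}\int_0^\infty T(\eta)\,\eta^{d/2-1}d\eta .
$$
Levels are unfolded by $\bar N(x)=\int_0^xD$.

For $j\ge2$, set
$$
s_j=D(x)\,\bar q(\nu_j/x)\,(\nu_j-\nu_{j-1}),\qquad
\mu_x(S)=\frac{\sum_{j:\,s_j\le S}T(\nu_j/x)}{\sum_jT(\nu_j/x)} . \tag{1.4}
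$$
To leading order, $s_j$ is an unfolded spacing inside one component. Thus $\mu_x$ is the weighted mean of [3], evaluated at energy $x$.

For the counting statistics we use
$$
\mathcal N(y,\ell)=\#\{j:y<\nu_j\le y+\ell\},\qquad \ell(x,y)=\frac{S}{D(x)\,\bar q(y/x)},
$$
$$
\phi_x(S,z)=\int_0^\infty\varrho(x,y)\big(1-z^{\mathcal N(y,\ell(x,y))}\big)\,dy\qquad(0^0=1).
$$

Let $M_X(S)$ be the fraction of levels below $X$ whose unfolded distance to the next level is at most $S$. Let $E_X(K,S)$ be the fraction of $\xi\in[0,\bar N(X)]$ for which $(\xi,\xi+S]$ contains exactly $K$ unfolded levels. Write $\langle F\rangle_X=\bar N(X)^{-1}\int_0^XF(x)D(x)\,dx$. Bounded ranges of $x$ do not affect the limits below.

**Theorem 1.** *Assume (1.2), and let $X\to\infty$.*

*(a) For every $S>0$ and $0\le z<1$, almost surely*
$$
\sum_{K\ge0}E_X(K,S)z^K-\big\langle e^{-\phi_x(S,z)}\big\rangle_X\longrightarrow0 .
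$$

*(b) Almost surely, for all $S>0$,*
$$
\int_0^S\big[M_X(\sigma)-\langle M_{\mu_x}(\sigma)\rangle_X\big]\,d\sigma\longrightarrow0 .
$$
*Every weak limit point of $M_X$ has the form (1.1), with $\bar\mu$ nondecreasing and $0\le\bar\mu\le1$. If $\mu_x\to\bar\mu$ at the continuity points of $\bar\mu$, then $M_X\to M_{\bar\mu}$ at those points.*

In the theorem the operator is fixed and the energy tends to infinity, with no average over $\omega$. The function $e^{-\phi_x}$ generates a compound Poisson law, so (a) also supplies the structure that [5] derives from independence.

Section II proves the theorem and discusses the three cases. Section III gives two sub-Poissonian examples, and Section IV concludes. The radial estimates are proved in Appendix A.

## II. Limiting Level Spacing Distribution

### A. Derivation of the limiting level spacing distribution

The function $\Lambda_n$ is increasing, with $q(0)\le\Lambda_n'\le q(1)$. Denote its inverse by $y_n(x)$. Component $n$ has a level just above $x$ exactly when some $\nu_j$ lies just above $y_n(x)$. We will show that the points $y_n(x)$ behave like a Poisson process when they are tested against any sparse set chosen in advance.

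Call $(\eta,\omega)$ *regular* if $0<\eta<1/q(0)$ and $\eta\ne1/q(1)$. At regular points, $A$ and $T[e]$ are smooth in $\eta$ and in any finite set of the $\omega_i$. When there is a turning point, this follows by using $q(r)$ as the integration variable and rescaling to a fixed interval.

**Lemma 1.** *(i) Uniformly in $\omega$, $x\ge1$ and $y\ge0$,*
$$
\#\{n:\Lambda_n(y)\le x\}=\Phi(x,y)+O(x^{1/4}).
$$

*(ii) Suppose that $(\eta,\omega)$, with $\eta=y_n(x)/x$, stays in a compact regular set. Put*
$$
\zeta_n=\Phi(x,y_n(x))-n+\sigma,
$$
*where $\sigma=0$ for $\eta<1/q(1)$ and $\sigma=1/4$ otherwise. Then, for each fixed $i$,*
$$
\zeta_n=O(x^{-1/2}),\qquad \partial_{\omega_i}\zeta_n=O(x^{-1/2}),\qquad \Lambda_n'(y_n(x))=\bar q(\eta)+O(x^{-1}).
$$

Summing (i) over the $\nu_j$ shows that the number of levels below $X$ is asymptotic to $\bar N(X)$.

Write $R=\sqrt X$. For an interval $J'\subset[X/2,2X]$, part (i) and the boundedness of $T$ give
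$$
\#\{n:\Lambda_n(y)\in J'\}\le C\big(|J'|/R+R^{1/2}\big). \tag{2.1}
$$
The substitution $x=\Lambda_n(y)$ then gives, for $F\ge0$ supported in $y\ge0$,
$$
\int_{J'}\sum_nF(y_n(x))\,dx\le C\big(|J'|/R+R^{1/2}\big)\int F. \tag{2.2}
$$
Both estimates hold for every $\omega$.

**Localization.** Fix a parameter $\omega^0$, with profile $q^0$, and a small $\kappa>0$. Define the union of two intervals
$$
\mathcal K_\kappa=\{\eta\in[\kappa,\,1/q^0(0)-\kappa]:\ |\eta-1/q^0(1)|\ge\kappa\}.
$$
Let $J=[X,(1+\epsilon)X]$, and let $\mathrm{Av}$ denote the uniform average over $x\in J$. Let $\mathcal U$ be a neighbourhood of $\omega^0$ obtained by restricting finitely many coordinates to intervals. We take $\epsilon\le\kappa$ and $\mathcal U$ small enough that the following hold for large $X$.

- The set $\mathcal K_{\kappa/4}\times\overline{\mathcal U}$ is regular.
- If $y\in X\mathcal K_\kappa$ and $x\in J$, then $y/x\in\mathcal K_{\kappa/2}$.
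- If $y_n(x)/x\in\mathcal K_{\kappa/3}$ for one $\omega\in\mathcal U$, then it stays in one interval of $\mathcal K_{\kappa/4}$ for all $\omega\in\mathcal U$.

The last property is available because, by min-max, a change $\delta q$ moves such a $y_n$ by $O(X\|\delta q\|_\infty+1)$.

**Proposition 1.** *Let $g=g_X:\mathbb R\to[0,1]$ be nonrandom measurable functions supported in $X\mathcal K_\kappa$. Suppose that $\int_Ig\le C_0$ for every interval $I$ of length $R$. Put $\theta(x)=\int g(y)\varrho(x,y)\,dy$. Then for almost every $\omega\in\mathcal U$, as $X$ runs through the powers of $1+\epsilon$,*
$$
\mathrm{Av}\Big[\prod_n\big(1-g(y_n(x))\big)-e^{-\theta(x)}\Big]\longrightarrow0 .
$$

No smoothness of $g$ is required. This is what allows arbitrary clustering of the $\nu_j$. The proof uses two lemmas.

**Lemma 2.** *For each $k$ there is a $P$ with the following property. The vector of divided differences*
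$$
G=\big([\eta_1]A,\ [\eta_1,\eta_2]A,\ \dots,\ [\eta_1,\dots,\eta_k]A\big)
$$
*is a submersion in $(\omega_1,\dots,\omega_P)$, uniformly for $\omega\in\overline{\mathcal U}$ and $\eta_1,\dots,\eta_k\in\mathcal K_{\kappa/2}$. Coincident nodes are allowed.*

*Proof.* The derivatives of $G$ are continuous on this compact set. It therefore suffices to show that at each point the vectors $\partial_{\omega_i}G$, $i\ge1$, span $\mathbb R^k$.

We have $\partial_{\omega_i}A=-\eta T[e_i]$. If the vectors did not span, there would be a nontrivial relation
$$
\sum_{l,m}c_{lm}\,\partial_\eta^m\big(\eta T[e]\big)(\eta_l)=0
$$
for every $e=e_i$, where the sum is over distinct nodes $\eta_l$. By density the relation holds for every smooth $e$. Choosing $e$ supported near $r=0$ gives
$$
\sum_{l,m}c_{lm}\,\partial_\eta^m\big[\eta(1-\eta s)^{-1/2}\big]_{\eta=\eta_l}=0
$$
for $s=q(r)$ in an interval. This identity continues analytically to $\operatorname{Im}s>0$. The term $(l,m)$ has a singularity of exact order $m+\frac12$ at $s=1/\eta_l$, and no other finite singularity. Hence all $c_{lm}$ vanish, a contradiction. ∎

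Take $P$ large enough to include the coordinates restricted by $\mathcal U$. Freeze $\omega_i$ for $i>P$, and write $d\omega=d\omega_1\cdots d\omega_P$. Let $\psi\ge0$ be a $C^1$ function with compact support in the open box corresponding to $\mathcal U$.

Until the end of the proof of Proposition 1, constants may depend on $k$, $\kappa$, $\epsilon$, $C_0$, the support of $\psi$ and its $C^1$ norm. They do not depend on the frozen coordinates.

**Lemma 3.** *Let $x_1,\dots,x_k\in J$. For $\mathbf t\in(X\mathcal K_\kappa)^k$ put*
$$
\eta_i=t_i/x_i,\qquad \beta=R^{-1}\max_i\prod_{l\ne i}|\eta_i-\eta_l|^{-1}.
$$
*Sum, over $\mathbf n=(n_1,\dots,n_k)$, the images of $\psi\,d\omega$ under the maps $\omega\mapsto(y_{n_i}(x_i))_{i\le k}$. For a small constant $c>0$, the resulting measure has, on the set where $\beta<cR$, the density*
$$
\int\psi\prod_{i=1}^k\varrho(x_i,t_i)\,d\omega+O\big(R^{-k}\beta(1+\beta)^k\big). \tag{2.3}
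$$

*Proof.* Fix $\mathbf t$. Only those $n_i$ matter for which $|\Phi(x_i,t_i)-n_i|\le2$ somewhere in $\mathcal U$. At such a point, Lemma 1(i) gives $y_{n_i}(x_i)=t_i+o(X)$. By our choice of $\mathcal U$, Lemma 1(ii) then applies throughout $\mathcal U$.

Set $F_i(\omega)=\Phi(x_i,t_i)-\zeta_{n_i}$, with $\zeta_{n_i}$ taken at energy $x_i$. Then
$$
F_i-(n_i-\sigma_i)=\Phi(x_i,t_i)-\Phi(x_i,y_{n_i}(x_i)).
$$
This vanishes exactly when $y_{n_i}(x_i)=t_i$, and there $\nabla F_i=\varrho(x_i,t_i)\nabla y_{n_i}$. By the coarea formula, the density contributed by $\mathbf n$ equals the density at $\mathbf n-\boldsymbol\sigma$ of the image under $F$ of
$$
\tilde\psi\,d\omega,\qquad \tilde\psi=\psi\prod_i\varrho(x_i,t_i),\qquad \|\tilde\psi\|_{C^1}=O(R^{-k}).
$$
The submersion property needed for this step follows from (2.4) below.

Newton's interpolation formula gives $(\Phi(x_i,t_i))_i=\mathsf B\,G$. The matrix $\mathsf B^{-1}$ divides the $i$th coordinate by $\sqrt{x_i}$ and then forms divided differences. Thus $\|\mathsf B^{-1}\|\le C\beta$, and
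$$
F=\mathsf B\,(G-\mathsf B^{-1}\boldsymbol\zeta),\qquad \|\mathsf B^{-1}\boldsymbol\zeta\|_{C^1}\le C\beta/R. \tag{2.4}
$$

Let $f$ be the density of the image of $\tilde\psi\,d\omega$ under $G$. Using a partition of unity and Lemma 2, complete $G$ to local coordinate systems. In these coordinates $f$ is an integral of $\tilde\psi$ divided by a Jacobian. It has bounded support and Lipschitz norm $O(R^{-k})$.

A perturbation of $G$ of small $C^1$ size $h$ changes the inverse coordinate maps and the Jacobians by $O(h)$. It therefore changes the density by $O(hR^{-k})$ uniformly. By (2.4), the total density is
$$
|\det\mathsf B|^{-1}\sum_{\mathbf n}\Big[f\big(\mathsf B^{-1}(\mathbf n-\boldsymbol\sigma)\big)+O(R^{-k-1}\beta)\Big],
$$
where $\mathsf B^{-1}(\mathbf n-\boldsymbol\sigma)$ is confined to a bounded set.

This is a Riemann sum whose cells have volume $|\det\mathsf B|^{-1}$ and diameter $O(\beta)$. The cells involved have total volume $O((1+\beta)^k)$. Since $\int f=\int\tilde\psi\,d\omega$, we obtain (2.3). ∎

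*Proof of Proposition 1.* Fix a finite number of moments to be considered. Put $\delta=R^{-\gamma}$, with $\gamma>0$ sufficiently small in terms of that number.

Divide $X\mathcal K_\kappa$ into $O(1/\delta)$ cells $I_a$ of length at most $\delta X$, separated by buffers of length $\delta^2X$. The integral of $g$ over the buffers is $O(\delta R)$. By (2.2) and $\varrho=O(1/R)$, setting $g=0$ on the buffers changes both terms of the proposition by $O(\delta)$. We do so.

With $g_a=g1_{I_a}$, define
$$
Z_a=\sum_ng_a(y_n),\qquad Z_a^{(2)}=\sum_{n\ne n'}g_a(y_n)g_a(y_{n'}),\qquad W_a=1-\prod_n(1-g_a(y_n)).
$$
Then $0\le W_a\le1$ and $Z_a-Z_a^{(2)}\le W_a\le Z_a$. Also $\int g_a=O(\delta R)$, so $\theta_a=\int g_a\varrho\,dy=O(\delta)$. Let
$$
\Sigma_k(x)=\sum_{a_1,\dots,a_k\ \mathrm{distinct}}W_{a_1}\cdots W_{a_k}.
$$

*Step 1: separated cells.* Suppose that the sets $I_{a_i}/x_i$ are at mutual distances at least $\delta^2/2$. Then $\beta\le CR^{-1}\delta^{-2k}$, and Lemma 3 gives
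$$
\int\psi\prod_{i=1}^kZ_{a_i}(x_i)\,d\omega=\int\psi\prod_{i=1}^k\theta_{a_i}(x_i)\,d\omega+O(\delta^{k+1}). \tag{2.5}
$$
This applies in particular to distinct cells at a common energy.

*Step 2: two points in one cell.* For distinct cells at a common energy, we claim that
$$
\int\psi\,Z^{(2)}_{a_1}\prod_{i=2}^kZ_{a_i}\,d\omega=O(\delta^{k+1}). \tag{2.6}
$$
Let the two points in $I_{a_1}$ be at distance $uX$. Lemma 1(ii) and $\varrho=O(1/R)$ imply $u\ge c'/R$ for some $c'>0$. Apply Lemma 3 to all $k+1$ points. Here $\beta\le C\delta^{-2k}/(Ru)\le C\delta^{-2k}$, and the density is at most $CR^{-k-1}(1+\beta)^{k+2}$.

For $u\ge R^{-1/2}$ the quantity $\beta$ is bounded, so this range contributes $O(\delta^{k+1})$. For $u<R^{-1/2}$, the integral of $g$ over the second point is $O(R^{1/2})$. This range contributes $O(R^{-1/2}\delta^{-2k(k+2)})$, which proves (2.6) when $\gamma$ is small.

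Now sum (2.5) and (2.6) over the $O(\delta^{-k})$ tuples of cells, using
$$
0\le\prod_iZ_{a_i}-\prod_iW_{a_i}\le\sum_iZ^{(2)}_{a_i}\prod_{l\ne i}Z_{a_l}.
$$
Since $\theta_a=O(\delta)$ and $\theta=O(1)$, the result is
$$
\int\psi\,\Sigma_k(x)\,d\omega=\int\psi\,\theta(x)^k\,d\omega+O(\delta). \tag{2.7}
$$
Put $W=\sum_aW_a$. As $W_a\le1$, we have $W^l\le C_l\sum_{i\le l}\Sigma_i$. Hence $\int\psi W^l\,d\omega=O(1)$ for all the orders $l$ under consideration.

*Step 3: two energies.* For $x,x'\in J$, write $a\sim a'$ if the distance between $I_a/x$ and $I_{a'}/x'$ is less than $\delta^2$. Expand the product $\Sigma_k(x)\Sigma_k(x')$. By (2.5), the terms containing no related pair have $\psi$-integral at most
$$
\int\psi\,\theta(x)^k\theta(x')^k\,d\omega+O(\delta).
$$
The other terms sum to at most $k^2V\,W(x)^{k-1}W(x')^{k-1}$, where
$$
V=\sum_{a\sim a'}W_a(x)W_{a'}(x').
$$
Each $a$ has $O(1)$ partners, so $V\le CW(x)$.

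For fixed $x,a,a'$, the relation $a\sim a'$ confines $x'$ to an interval of length $O(\delta X)$. By (2.2), the integral of $W_{a'}(x')$ over that interval is $O(\delta^2X)$. Summing over $a'$ and $a$ gives
$$
\mathrm{Av}_{x'}V\le C\delta\,W(x).
$$
The Cauchy-Schwarz inequality and the moment bounds for $W$ show that the terms with a related pair contribute $O(\delta^{1/2})$, after integration in $\omega$ and averaging in $x,x'$.

We may also apply (2.7) with the weight $\psi\,\theta(x')^k$, whose $C^1$ norm is bounded. Expanding the square therefore gives
$$
\int\psi\,\big|\mathrm{Av}(\Sigma_k-\theta^k)\big|^2\,d\omega=O(\delta^{1/2}).
$$
The right side is summable along a geometric sequence of $X$. Exhaust the box by the sets $\{\psi>0\}$ and apply Fubini's theorem to the frozen coordinates. It follows that $\mathrm{Av}(\Sigma_k-\theta^k)\to0$ almost everywhere in $\mathcal U$.

Finally, $\prod_n(1-g(y_n))=\prod_a(1-W_a)$. By Bonferroni's inequalities this product lies between consecutive partial sums of $\sum_k(-1)^k\Sigma_k/k!$. Since $\theta$ is bounded, letting the number of moments increase proves the proposition. ∎

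*Proof of Theorem 1(a).* From here on, constants are independent of $\kappa$ and $\epsilon$ once $X$ is large enough.

Define $x^+$ by $\bar N(x^+)=\bar N(x)+S$, and let $K(x)$ be the number of levels in $(x,x^+]$. We have $x^+-x\sim S/D(x)=O(R^{1-d})$. By Lemma 1(ii), if $y_n(x)\in X\mathcal K_\kappa$, then component $n$ contributes
$$
\mathcal N\big(y_n(x),\,(1+o(1))\,\ell(x,y_n(x))\big)
$$
levels to $K(x)$.

Put $\ell^\pm(y)=(1\pm\kappa)\,\ell(X,y;\omega^0)$. These functions are nonrandom. After shrinking $\epsilon$ and $\mathcal U$, they enclose the length just displayed. Define
$$
g^\pm(y)=1_{X\mathcal K_\kappa}(y)\,\big(1-z^{\mathcal N(y,\ell^\pm(y))}\big).
$$
By (1.2), an interval of length $R$ in this range contains $O(R^{d-1})$ of the $\nu_j$. Each of them contributes $O(R^{1-d})$ to the integral of $\mathcal N(y,\ell^\pm)$. Thus $g^\pm$ satisfy the hypothesis of Proposition 1.

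Consider next a level $\Lambda_n(\nu_j)\in(x,x^+]$ with $y_n(x)\notin X\mathcal K_\kappa$. For $\epsilon$ and $\mathcal U$ small, $\nu_j/X$ must lie within $O(\kappa)$ of $0$, $1/q^0(1)$ or $1/q^0(0)$. There are $O(\kappa^{1/2}R^d)$ such indices $j$. By (2.1), each contributes $O(R^{-d})$ to $\mathrm{Av}\,K(x)$.

Outside a fraction $O(\kappa^{1/2})$ of $J$, we therefore have
$$
\prod_n\big(1-g^+(y_n)\big)\le z^{K(x)}\le\prod_n\big(1-g^-(y_n)\big). \tag{2.8}
$$

The same count shows that the range $y\notin X\mathcal K_\kappa$ contributes $O(\kappa^{1/2})$ to $\phi_x$. Changing $\ell^-$ to $\ell^+$ changes the set of $y$ associated with each $\nu_j$ by a length $O(\kappa R^{1-d})$. Since $\varrho=O(1/R)$ and $O(R^d)$ indices are involved,
$$
\int g^\pm\varrho\,dy=\phi_x(S,z)+O(\kappa^{1/2}).
$$
Proposition 1 and (2.8) now give, almost everywhere in $\mathcal U$,
$$
\limsup\big|\mathrm{Av}\big(z^{K(x)}-e^{-\phi_x(S,z)}\big)\big|\le C\kappa^{1/2}.
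$$

Add these estimates over the consecutive intervals $J$. On each interval $D$ varies by a factor $1+O(\epsilon)$, and a final incomplete interval has relative weight $O(\epsilon)$. The upper limit of the absolute difference in (a) is thus $O(\kappa^{1/2})$. Finitely many sets $\mathcal U$ cover the compact parameter space. Letting $\kappa\to0$ along a sequence proves (a). ∎

*Proof of Theorem 1(b).* Split the integral defining $\phi_x(S,0)$ at the points $\nu_j$. By uniform continuity of $T[q]$ and $\bar q$,
$$
\begin{aligned}
\phi_x(S,0)&=\sum_{j\ge2}\varrho(x,\nu_j)\min\{\ell(x,\nu_j),\,\nu_j-\nu_{j-1}\}+o(1)\\
&=\sum_{j\ge2}\frac{T(\nu_j/x)}{\sqrt x\,D(x)}\min(S,s_j)+o(1)=\int_0^S(1-\mu_x)\,d\sigma+o(1).
\end{aligned} \tag{2.9}
$$
The last step uses $\sum_jT(\nu_j/x)\sim\sqrt x\,D(x)$, which follows from (1.2).

A spacing of length $s$ contributes $\min(S,s)$ to the measure of the set of occupied windows. Since the number of levels below $X$ is asymptotic to $\bar N(X)$,
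$$
1-E_X(0,S)=\int_0^S(1-M_X)\,d\sigma+o(1).
$$
On the other hand, (1.1) gives
$$
1-\exp\Big[-\int_0^S(1-\mu_x)\,d\sigma\Big]=\int_0^S(1-M_{\mu_x})\,d\sigma .
$$
Part (a) with $z=0$ proves the first assertion of (b) for rational $S$. Both integrals are Lipschitz in $S$, so it holds for all $S$. If $\mu_x\to\bar\mu$, the convergence of $M_X$ at continuity points follows from monotonicity.

In general, $\exp[-\int_0^S(1-\mu_x)]$ is log-convex in $S$. Averages and limits of log-convex functions are log-convex. So any limit point $E(S)$ of $E_X(0,S)$ is log-convex and nonincreasing, with $e^{-S}\le E\le1$. Then $\bar\mu=1+E'/E$, with the right derivative, is nondecreasing with values in $[0,1]$. The corresponding spacing distribution is $1+E'=M_{\bar\mu}$. ∎

### B. Properties of the limiting level spacing distribution

The following statements hold for almost every warping function.

**Case 1.** Suppose that for every $C$ the indices with $\nu_j-\nu_{j-1}\le C\nu_j^{(1-d)/2}$ have density zero. Then $\mu_x(S)\to0$ by (1.4), and $M_X(S)\to1-e^{-S}$.

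This condition is much weaker than Poisson statistics for the fibre. When $d=2$, it only excludes a positive proportion of gaps of size $O(\nu_j^{-1/2})$, while the mean gap is of order one. It also holds when $Y$ is an interval, which gives a warped version of the rectangular billiard.

**Case 2.** Let $Y$ be the circle of length $2\pi$ with a delta potential of strength $b\ge0$. The odd eigenvalues are $m^2$. The even ones solve $2\sqrt\nu\tan(\pi\sqrt\nu)=b$, so they equal $m^2+b/\pi+o(1)$. Thus half of the gaps tend to $b/\pi$ and the others diverge. Here $D=\frac12\int_0^1q^{-1/2}dr$ is constant, and
$$
\bar\mu(S)=\frac1{2D}\int_{\{bD\bar q(\eta)\le\pi S\}}T(\eta)\,\eta^{-1/2}\,d\eta,\qquad \bar\mu(\infty)=\tfrac12 .
$$

**Case 3.** Let $Y$ be the round sphere $S^2$ and let $U\ge0$ be any bounded potential. The $\nu_j$ form clusters of bounded width near $l(l+1)$, a structure studied in detail by Weinstein [16].

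In (2.9), the $O(\sqrt x)$ gaps between clusters contribute $O(S/\sqrt x)$. The gaps inside clusters have total length $O(\sqrt x)$ and are weighted by $\varrho=O(x^{-1/2})$. Hence $\limsup_x\phi_x(S,0)$ is bounded independently of $S$. Every limit law therefore has $\int_0^\infty(1-\bar\mu)<\infty$, and so belongs to Case 3. No bounded angular potential restores Poisson statistics.

## III. Example

Take $Y=S^2$, with polar angle $\vartheta$ and azimuth $\varphi$, and let $U=U(\vartheta)$. The classical system is integrable, with commuting integrals $H$, $|\mathbf L|^2+U$ and $L_z$. To remove the degeneracy between $m$ and $-m$, we keep the functions odd in $\varphi$. The fibre eigenvalues are then $\nu_{lm}$ with $1\le m\le l$.

For $b>0$ we consider the quadrupole potential $b\cos^2\vartheta$ and the ring-shaped potential $b/\sin^2\vartheta$ of Hartmann's type [17]. The latter is defined by its Friedrichs extension. Put
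$$
\tau=\frac1\pi\int_0^1\frac{dr}{q},\qquad a(\eta)=\frac{b\,\tau\,\bar q(\eta)}{2\sqrt\eta},\qquad
\Gamma=\frac b4\int_0^1\!\sqrt q\,dr,\qquad B=\frac1\tau\int_0^\infty T\sqrt a\,d\eta .
$$
Exchanging the integrations in $r$ and $\eta$ gives $\int T\,d\eta=\tau$ and $\tau^{-1}\int Ta\,d\eta=\Gamma$.

**Theorem 2.** *For almost every $q$, the distribution $M_X$ converges to a continuous law $M_{\bar\mu}$ of Case 3, as follows.*

*(a) For $U=b\cos^2\vartheta$,*
$$
1-\bar\mu(S)=\frac1\tau\int_0^\infty T(\eta)\Big(1-\frac S{a(\eta)}\Big)_+d\eta ,
$$
*and as $S\to\infty$,*
$$
1-M_{\bar\mu}(S)\sim\frac{b^2\tau}{24\pi}\Big(\int_0^1q\,dr\Big)^2e^{-\Gamma/2}\,S^{-2}.
$$

*(b) For $U=b/\sin^2\vartheta$,*
$$
1-\bar\mu(S)=\frac1\tau\int_0^\infty T(\eta)\min\Big\{1,\sqrt{a(\eta)/S}\Big\}\,d\eta ,
$$
*and as $S\to\infty$,*
$$
1-M_{\bar\mu}(S)\sim B\,S^{-1/2}\exp\big(\Gamma-2B\sqrt S\big).
$$

*Proof.* We first find the gaps inside a cluster. Write $t=m/l$.

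For (a), at fixed $m$, multiplication by $\cos\vartheta$ couples the spherical harmonics of degrees $l-1$ and $l$ with coefficient $\alpha_l$, where $\alpha_l^2=(l^2-m^2)/(4l^2-1)$. The second-order perturbation term is
$$
b^2\Big[\frac{\alpha_{l-1}^2\alpha_l^2}{4l-2}-\frac{\alpha_{l+1}^2\alpha_{l+2}^2}{4l+6}\Big]=O(l^{-2}),
$$
uniformly in $m$. The higher orders sum to $O(l^{-2})$, because the perturbation is bounded and the unperturbed gaps are of order $l$. The first-order term is $b(\alpha_l^2+\alpha_{l+1}^2)$, so
$$
\nu_{lm}=l(l+1)+b\,\frac{2l(l+1)-2m^2-1}{(2l-1)(2l+3)}+O(l^{-2}).
$$
For $t$ bounded away from zero, these values are decreasing in $m$, with gaps $(1+o(1))\,bt/l$.

For (b), the potential replaces $m^2$ by $m^2+b$ in the associated Legendre equation. Therefore, exactly,
$$
\nu_{lm}=\big(l+\tfrac12+\sqrt{m^2+b}-m\big)^2-\tfrac14 .
$$
Apart from $O(1)$ values of $m$ for each $l$, different clusters do not interlace. For $t$ bounded away from zero, all but $O(1)$ gaps in each cluster equal $(1+o(1))\,b/(lt^2)$.

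In both cases (1.2) holds with $d=2$ and $c_Y=1/2$, and so $D(x)=\tau\sqrt x/2$. Under the weights in (1.4), the pair $(\eta,t)=(l^2/x,\,m/l)$ has the limiting distribution $\tau^{-1}T(\eta)\,d\eta\,dt$ on $(0,\infty)\times(0,1)$.

The spacing $s_j$ tends to $a(\eta)t$ in (a), and to $a(\eta)/t^2$ in (b). Integrating over $t$ gives the two formulas for $\bar\mu$. Both are continuous, vanish at zero and tend to one. Theorem 1(b) gives the convergence of $M_X$.

It remains to find the tails. In (a), $\int_0^\infty(1-\bar\mu)=\Gamma/2$. As $\eta\to0$, we have $T\to1/(2\pi)$ and $a\sim a_0\eta^{-1/2}$, where $a_0=\frac12b\tau\int q\,dr$. Hence
$$
1-\bar\mu(S)\sim\frac{a_0^2}{6\pi\tau S^2}.
$$

In (b), dominated convergence gives $1-\bar\mu(S)\sim BS^{-1/2}$. Moreover,
$$
\int_0^S(1-\bar\mu)\,d\sigma=2B\sqrt S-\Gamma+\frac1\tau\int_{\{a>S\}}T\,(\sqrt a-\sqrt S)^2\,d\eta .
$$
The last term tends to zero because $Ta$ is integrable. Substitution in (1.1) completes the proof. ∎

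The two examples also differ in their means. The ring-shaped law has mean one. The quadrupole law has mean $1-e^{-\Gamma/2}$ and infinite variance. In that system a fraction $e^{-\Gamma/2}$ of the unfolded energy axis is taken up by rare gaps whose lengths diverge.

## IV. Conclusion and Discussion

For warped products with almost every profile, the formula of Makino and Tasaki follows from the Schrödinger equation and Weyl's law for the fibre. Independence of the components is not assumed. Their convergence assumption is needed only to select a single limit, since every limit point has the form (1.1) without it.

To our knowledge, Theorem 2 gives the first proof of a Case 3 law, other than a point mass, for the spectrum of a fixed Schrödinger operator. The mechanism is simple. The angular potential splits each rotational multiplet into a ladder whose steps are comparable to the mean spacing of the whole spectrum. Different ladders are asymptotically independent, but too few of them overlap to produce Poisson statistics.

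These examples do not contradict the generic Berry-Tabor conjecture. At high energy the potential is of lower order, and the leading geodesic flow is degenerate because of its spherical symmetry.

The proof uses infinitely many random coefficients, although their amplitudes may be arbitrarily small and may decay exponentially. It gives no particular profile for which the conclusion holds, and the exceptional set may depend on the fibre. The flat rectangular billiard studied numerically in [3] is not covered.

## Appendix A: Radial asymptotics

**Proof of Lemma 1(i).** Divide $[0,1]$ into $\lceil x^{1/4}\rceil$ equal intervals and use Dirichlet-Neumann bracketing. The boundary conditions cost $O(1)$ per interval. Since $q$ is monotone, the upper and lower sums for $\int(x-yq)_+^{1/2}dr$ differ by $O(x^{1/2}/x^{1/4})$. The bounded term $p$ changes the integrand by $O(1)$. This proves (i).

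**Proof of Lemma 1(ii).** The estimate for $\zeta_n$ is the standard Bohr-Sommerfeld rule. With two Dirichlet walls and no turning point, it reads
$$
\int_0^1(x-yq)^{1/2}dr=\pi n+O(x^{-1/2}).
$$
With one wall and one simple turning point, the integral is over the allowed region and $n$ is replaced by $n-\frac14$. These rules follow from the Liouville-Green and Airy approximations with error bounds [18, Chs. 6 and 11]. The bounds are uniform on compact regular sets.

We derive the other two estimates from the classical third-order equation for the square of a solution. Let $u$ be the real normalized eigenfunction. Put $Q=1-\eta q$ and $\Omega=xQ-p$, so that $u''+\Omega u=0$. Then $v=u^2$ satisfies
$$
v'''+4\Omega v'+2\Omega'v=0,
$$
with $v=v'=0$ at both ends. For smooth $\chi$ vanishing at both ends, integration by parts gives $\int(\chi'''+4\Omega\chi'+2\Omega'\chi)\,v\,dr=0$. Consequently
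$$
\int_0^1(4Q\chi'+2Q'\chi)\,u^2\,dr=O\big(\|\chi\|_{C^3}/x\big). \tag{A1}
$$

Given a smooth $e$, put $\bar e=T[e]/T$. We solve
$$
4Q\chi'+2Q'\chi=e-\bar e .
$$
If there is no turning point, take $\chi=\frac14Q^{-1/2}\int_0^r(e-\bar e)Q^{-1/2}$. This vanishes at both ends, by the definition of $\bar e$.

If there is a turning point $r_*$, write $Q(r)=(r_*-r)h(r)$, with $h$ smooth and positive. Take
$$
\chi(r)=-\frac1{4\sqrt{h(r)}}\int_0^1\frac{e(r_s)-\bar e}{\sqrt{s\,h(r_s)}}\,ds,\qquad r_s=r_*+s(r-r_*).
$$
This is a smooth solution on all of $[0,1]$, and $\chi(0)=0$. Multiply it by a cutoff that vanishes near $r=1$ and equals one up to a fixed distance beyond $r_*$.

The error introduced by the cutoff is controlled by the mass of $u^2$ in that part of the forbidden region. For a smooth $\xi$ supported in the forbidden region, away from $r_*$, we have
$$
\int\big(|(\xi u)'|^2-\Omega\,\xi^2u^2\big)\,dr=\int\xi'^2u^2\,dr,
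$$
and $-\Omega\ge cx$ on the support of $\xi$. The mass in question is therefore $O(1/x)$. In both cases (A1) yields
$$
\int_0^1e\,u^2\,dr=\bar e+O(1/x). \tag{A2}
$$

The Hellmann-Feynman formula and (A2) now give
$$
\Lambda_n'=\bar q+O(1/x),\qquad \partial_{\omega_i}y_n=-y_n\,\frac{T[e_i]}{T[q]}+O(1).
$$
The dependence of $p$ on $\omega_i$ is included in the $O(1)$ term. Finally,
$$
\partial_{\omega_i}\zeta_n=-\sqrt x\,\eta\,T[e_i]-x^{-1/2}\,T[q]\,\partial_{\omega_i}y_n=O(x^{-1/2}),
$$
because the leading terms cancel. ∎
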